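\documentclass[paper=a4]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}

\title{Certifying $k$-Edge-Connectivity in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $k\ge 2$, we give a deterministic certifying algorithm for
$k$-edge-connectivity that runs in linear time. It answers either with a cut of
fewer than $k$ edges or with a sequence of Lov\'asz--Mader operations that builds
the input from two vertices joined by $k$ parallel edges. Previously, such an
algorithm was known only for $k\le 3$.

For fixed $k$ we also obtain, in linear time, a minimal $k$-edge-connected
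spanning subgraph of a $k$-edge-connected graph, and a $k$-arc-connected
orientation and $k$ edge-disjoint spanning trees of a $2k$-edge-connected graph.
\end{abstract}

\section{Introduction}

A program that tests a graph for $k$-edge-connectivity can justify a negative
answer by printing a cut. A positive answer is a statement about all cuts, and
the user usually has to take it on trust. This is unsatisfactory, because the
fastest tests are long and intricate. A \emph{certifying
algorithm}~\cite{McConnell} removes the need for trust: it accompanies either
answer with evidence that a short, independent program can check.

Mehlhorn, Neumann, and Schmidt~\cite{MNS} gave a linear time certifying algorithm
for $3$-edge-connectivity. Their evidence is a \emph{Mader sequence}, which builds
the graph by simple operations that preserve its connectivity. Such sequences
exist for every $k$~\cite{Lovasz,Mader}, and the conclusion of~\cite{MNS} leaves
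open how to compute them for larger $k$. Since then, Korhonen~\cite{Korhonen} has
shown that $k$-edge-connectivity can be \emph{decided} in linear time for every
fixed $k$, but his algorithm gives no certificate for a positive answer. To our
knowledge, the best bound for a certifying algorithm with fixed $k\ge4$ has
remained Gabow's $O(m+n\log n)$~\cite{Gabow}, for graphs with $n$ vertices and $m$
edges.

Our main result (Theorem~\ref{thm:main}) is a deterministic algorithm that, for
any $k\ge2$, returns a cut with fewer than $k$ edges or a Mader sequence in time
$f(k)\,n+O(m)$. The function $f$ is very large, so the result is about asymptotic
complexity. The checker, on the other hand, is elementary and takes time $O(n+m)$
with a constant that does not depend on $k$. We use Korhonen's algorithm as a
subroutine, but a user who runs the checker need not rely on it.

We find the sequence backwards, by taking the graph apart. One step can create
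cuts of size $k$ that forbid other steps far away, and we cannot afford a
connectivity test for each step. Our main tool (Theorem~\ref{thm:switch}) takes
any collection of local modifications and performs, in linear total time, a
\emph{maximal} set of them that keeps the graph $k$-edge-connected. A maximal set
of backward steps either removes a constant fraction of the vertices or leaves
many cuts of size $k$, along which the problem splits into independent parts.

Section~\ref{sec:prelim} recalls the operations and the results we use.
Sections~\ref{sec:switch} and~\ref{sec:settle} develop the main tool.
Section~\ref{sec:pieces} splits a graph along cuts of size $k$,
Section~\ref{sec:batch} applies the tool to one part, and
Section~\ref{sec:linear} combines the two. The checker is described in
Section~\ref{sec:verify}, and orientations and spanning trees are treated in
Section~\ref{sec:orient}.

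\section{Related Work}

Linear time certifying algorithms are known for $k=2$ (see~\cite{Schmidt}) and
$k=3$~\cite{MNS,Tsin}. Linear time without a certificate for positive answers was
reached for $k=4$ in~\cite{GIK,Nadara}, for $k=5$ in~\cite{Kosinas}, and for all
fixed $k$ in~\cite{Korhonen}. Gabow's algorithm~\cite{Gabow} runs in time
$O(m+k^2n\log(n/k))$ and packs $k$ spanning trees into the bidirected graph; this
packing is a certificate. Undoing a Mader operation requires splitting off
vertices. The algorithms for this task in~\cite{BHKP,LauYung} take near-linear
time for fixed $k$, with polylogarithmic factors. For uses of the construction,
see the survey~\cite{KovacsVegh} and the work of Hoyer and Thomas on
edge-independent trees~\cite{HoyerThomas}.

The closest predecessor of our main tool is the linear time algorithm of Han,
Kelsen, Ramachandran, and Tarjan~\cite{HKRT} for minimal $2$-edge-connected
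spanning subgraphs. Like them, we alternate between deciding the fate of some
edges and shrinking the graph. We borrow three further ideas. Exchanging a part
with small boundary for an equivalent small part is familiar from protrusion
replacement~\cite{Meta} and recursive understanding~\cite{KT}. Our small
equivalents are the mimicking networks of~\cite{Hagerup}, truncated at $k$ as
in~\cite{Sparsification}. The successive forests in Lemma~\ref{lem:case1} are a
hypergraph form of the sparse certificates of~\cite{NI}. Splitting a graph along
its minimum cuts is also standard; it is used, for example, in~\cite{GIK}.

\section{Preliminaries}\label{sec:prelim}

Graphs may have loops and parallel edges. We fix $k\ge 2$ and put
$r=\lfloor k/2\rfloor$. The machine model is the word RAM. Unless we say
otherwise, constants and $O$-notation may depend on $k$.

For a vertex set $X$, let $\delta(X)$ be the set of edges with exactly one end in
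$X$, and let $d(X)=|\delta(X)|$. The \emph{degree} of $v$ is $d(v)=d(\{v\})$. If
$\emptyset\ne X\ne V$, then $\delta(X)$ is a \emph{cut}. A cut is \emph{small} if
it has fewer than $k$ edges. A graph is \emph{$k$-edge-connected} if it has at
least two vertices and no small cut. It is \emph{minimal} if, in addition, no edge
can be deleted without creating a small cut. The graph $K_2^k$ has two vertices
and $k$ edges joining them. Contracting a vertex set deletes the edges inside it.

To \emph{pinch} a set of edges with a new vertex $z$, subdivide each of them and
identify the subdivision vertices into $z$. The \emph{Mader operations} are:
\begin{compactenum}[(M1)]
\item Add an edge, possibly a loop.
\item Pinch $r$ edges with a new vertex $z$. If $k$ is odd, also add an edge from
$z$ to an old vertex.
\item (Only for odd $k$.) Pinch $r$ edges with a new vertex $z$. In the resulting
graph, pinch $r$ edges, not all incident with $z$, with a new vertex $z'$. Add an
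edge $zz'$.
\end{compactenum}

\begin{theorem}[Lov\'asz~\cite{Lovasz} for even $k$, Mader~\cite{Mader} for odd $k$]
A graph is $k$-edge-connected if and only if it arises from $K_2^k$ by a sequence
of Mader operations.
\end{theorem}

We call such a sequence a \emph{Mader sequence}. For $k=3$ these are the sequences
of~\cite{MNS}. We need only the easy direction of the theorem.

\begin{lemma}\label{lem:sound}
Mader operations preserve $k$-edge-connectivity.
\end{lemma}
\begin{proof}
If a cut separates two old vertices, then each old edge between its sides yields
an edge of the cut, so the cut is not small. Any other cut has a side consisting
of new vertices. Each new vertex has degree $k$. In (M3), at most $r$ edges join
$z$ and $z'$, so $d(\{z,z'\})\ge 2k-2r>k$.
\end{proof}

We regard an edge as a pair of \emph{half-edges}, called mates of each other. To
\emph{split off} a loopless vertex $z$ of even degree, group its half-edges into
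pairs, join the mates of each pair into an edge, and remove $z$. Note that the
surviving half-edges stay at their vertices. The following \emph{reductions} are
inverse to (M1)--(M3).
\begin{compactenum}[(R1)]
\item Delete an edge.
\item Take a loopless vertex $z$ of degree $k$. If $k$ is odd, delete one edge at
$z$. Split off $z$.
\item (Only for odd $k$.) Take loopless vertices $z,z'$ of degree $k$ that are
joined by at least one and at most $r$ edges. Delete one edge $zz'$, split off $z'$
without creating a loop at $z$, and split off $z$.
\end{compactenum}
A reduction is recorded by naming the deleted edge and the pairs through their
half-edges. A list of reductions that turns $G$ into $K_2^k$ is, read backwards, a
Mader sequence for $G$.

We use the following two results. Here $\lambda(u,v)$ is the minimum size of a cut
separating $u$ and $v$.

\begin{theorem}[Mader~\cite{Mader}; see~\cite{Frank} for this form]\label{thm:split}
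Let $z$ be a loopless vertex of even degree in a $2$-edge-connected graph. Then $z$
can be split off so that $\lambda(u,v)$ is unchanged for all $u,v\neq z$.
\end{theorem}

\begin{theorem}[Korhonen~\cite{Korhonen}]\label{thm:korhonen}
For a graph $G$, the following can be computed deterministically in time
$k^{O(k^2)}(n+m)$.
\begin{compactenum}[(1)]
\item A \emph{cut tree}: a tree $T$ and a map $\gamma\colon V(G)\to V(T)$ with two
properties. For each edge of $T$, fewer than $k$ edges of $G$ run between the
preimages of its two sides. No small cut separates two vertices with the same
image.
\item If $G$ is simple, a tree decomposition with two properties. Adjacent bags
share at most $k$ vertices. If $X_1$ and $X_2$ are subsets of size $k+1$ of the
same bag, then no set of $k$ vertices meets all $X_1$--$X_2$ paths.
\end{compactenum}
\end{theorem}

These are special cases of Theorems~1 and~2 of~\cite{Korhonen}, which compute a
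$k$-Gomory-Hu tree and a $(k+1)$-lean tree decomposition, respectively. To apply
the former to a multigraph, drop the loops and subdivide every edge.

In a $k$-edge-connected graph, a set $X$ and its cut are \emph{tight} if $d(X)=k$.
A cut is \emph{nontrivial} if both sides have at least two vertices. Sets $X$ and
$Y$ \emph{cross} if $X\cap Y$, $X\setminus Y$, $Y\setminus X$, and
$V\setminus(X\cup Y)$ are all nonempty. In a minimal graph every edge lies in a
tight cut; in particular there are no loops. The following facts are standard.

\begin{lemma}\label{lem:tight}
Let $G$ be $k$-edge-connected and let $X$ be tight.
\begin{compactenum}[(1)]
\item $G[X]$ is connected.
\item If a tight set $Y$ crosses $X$, then $X\cap Y$ is tight and $k$ is even.
\item If $G$ is minimal, then so is the graph obtained by contracting
$V\setminus X$, and $G$ has a vertex of degree $k$.
\end{compactenum}
\end{lemma}
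\begin{proof}
(1): Otherwise some component of $G[X]$ is left by at most $k/2$ edges.

(2): By submodularity, $d(X\cap Y)+d(X\cup Y)\le 2k$, so $X\cap Y$ is tight. The
same holds for $X\setminus Y$. Finally,
$k=d(X)\equiv d(X\cap Y)+d(X\setminus Y)=2k \pmod 2$.

(3): Let $e$ be an edge inside $X$, and let $\delta(Y)$ be a tight cut containing
$e$. If $Y$ crosses $X$, replace $Y$ by $X\cap Y$. Otherwise $Y$ or its complement
is contained in $X$. So $e$ lies in the cut of a tight proper subset of $X$, and
this cut survives the contraction. The edges of $\delta(X)$ lie in a tight cut as
well. This proves the first claim. Together with (1), the argument also shows that
an inclusion-wise minimal tight set is a single vertex.
\end{proof}

\section{Switch Graphs}\label{sec:switch}

We now describe local modifications abstractly. Let $b$ be a positive constant;
our applications have $b\le 3k$. A \emph{switch graph} $\cG$ consists of a vertex
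set $V$, a set $F$ of \emph{fixed} edges, and a set $S$ of \emph{switches}. A
switch $s$ has a nonempty set $P_s\subseteq V$ of \emph{ports} and two sets $A_s$,
$B_s$ of edges with both ends in $P_s$. All these edge sets are disjoint from one
another and from $F$. We require that $|P_s|,|A_s|,|B_s|\le b$ and that the graph
$(P_s,A_s)$ is connected. \emph{Throwing} $s$ replaces $A_s$ by $B_s$. Thus
throwing a set $U\subseteq S$ gives the graph
\[
G(U)=\Bigl(V,\;F\cup\bigcup_{s\notin U}A_s\cup\bigcup_{s\in U}B_s\Bigr).
\]
The set $U$ is \emph{feasible} if $G(U)$ has no small cut. As part of the
definition, we require that $\emptyset$ is feasible and that \emph{subsets of
feasible sets are feasible}. Switch graphs with the same switches and the same
feasible sets are \emph{equivalent}. Loops play no role here and are discarded.

Put $\Delta=2k+2b$. A switch graph is \emph{normal} if the port sets are pairwise
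disjoint and every vertex meets at most $\Delta$ edges, counting fixed edges and
all $A_s$ and $B_s$. To \emph{expand} a vertex $v$, replace it by a path whose
consecutive vertices are joined by $k$ parallel fixed edges. Each fixed edge at
$v$, and each switch with port $v$, is attached to a vertex of its own on the path.
No small cut separates the path, so the result is equivalent. Expanding all
vertices gives a normal switch graph.

Our next goal is to make the size of a switch graph proportional to $|S|$. We
first describe how a vertex set interacts with the rest of a graph $G$. Let
$\emptyset\neq X\ne V$. For $J\subseteq\delta(X)$ and $Y\subseteq X$, let
$\operatorname{cost}(J,Y)$ count
\begin{compactitem}
\item the edges between $Y$ and $X\setminus Y$,
\item the edges of $J$ whose end in $X$ is not in $Y$, and
\item the edges of $\delta(X)\setminus J$ whose end in $X$ is in $Y$.
\end{compactitem}
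The \emph{type} of $X$ consists of the function
$J\mapsto\min\{k,\min_{Y\subseteq X}\operatorname{cost}(J,Y)\}$ and one bit that
tells whether $d(Y)<k$ for some nonempty $Y\subseteq X$. For a given $\delta(X)$ of
size $x$ there are at most $2(k+1)^{2^x}$ types.

\begin{lemma}\label{lem:type}
Whether $G$ has a small cut is determined by $G-X$, the outer ends of the edges of
$\delta(X)$, and the type of $X$.
\end{lemma}
\begin{proof}
The bit accounts for the cuts that do not split $V\setminus X$. Let
$\emptyset\ne Y'\subsetneq V\setminus X$, and let $J$ consist of the edges of
$\delta(X)$ with an end in $Y'$. Then
$d(Y'\cup Y)=d_{G-X}(Y')+\operatorname{cost}(J,Y)$ for every $Y\subseteq X$. This
accounts for the other cuts.
\end{proof}

\begin{lemma}\label{lem:shrink}
For every $x$ there is a constant $c(x)$ with the following property. Let
$X\ne V$ be a nonempty vertex set of a switch graph that contains no port and has
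$d(X)\le x$. In time linear in the size of the subgraph induced by $X$, we can
replace this subgraph by one with at most $c(x)$ vertices, each of degree at most
$\Delta$. The edges of $\delta(X)$ keep their outer ends, and the new switch graph
is equivalent to the old one.
\end{lemma}
\begin{proof}
The type of $X$ is the same in all graphs $G(U)$. For each $J\subseteq\delta(X)$,
at most $k$ augmenting path searches tell us whether some $Y$ has
$\operatorname{cost}(J,Y)<k$. If so, they give a set $Y_J$ of minimum cost.
Identify vertices of $X$ that belong to exactly the same sets $Y_J$. Among the at
most $2^{2^x}$ resulting vertices, reduce all edge multiplicities larger than $k$
to $k$.

The first step decreases no minimum and preserves the sets $Y_J$. The second step
changes no value that is truncated at $k$. The bit of the type is negative before
and after, because $G(\emptyset)$ has no small cut. So the type is unchanged, and
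Lemma~\ref{lem:type} gives equivalence. Finally, expand the new vertices.
\end{proof}

We refer to this replacement as \emph{shrinking} $X$. Suitable sets come from cut
trees. Let $Z\subseteq S$ be nonempty, let $G=G(\emptyset)$, and let
$G_Z=G-\bigcup_{z\in Z}A_z$. Let $(T,\gamma)$ be a cut tree of $G_Z$, rooted
arbitrarily, and let $Q\subseteq V(T)$ be nonempty and closed under lowest common
ancestors. The nonempty preimages of the nodes in $Q$ are the \emph{hubs}. The
nonempty preimages of the components of $T-Q$ are the \emph{regions}. Hubs and
regions partition $V$, and no small cut of $G_Z$ splits a hub. Recall that closing
a node set under lowest common ancestors at most doubles its size.

\begin{lemma}\label{lem:regions}
\leavevmode
\begin{compactenum}[(1)]
\item Every region $X$ has $d_{G_Z}(X)<2k$.
\item At most $|Q|$ regions contain no port of a switch in $Z$.
\item At most $k|Q|$ edges of $G_Z$ join different hubs.
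\end{compactenum}
\end{lemma}
\begin{proof}
Since $Q$ is closed under lowest common ancestors, each component of $T-Q$ is
attached to $Q$ by one or two tree edges. This gives (1). Call a component with
two attachments, or a tree edge with both ends in $Q$, a \emph{connector}. The
connectors form the edges of a tree on $Q$, so there are fewer than $|Q|$ of them.

Let $X$ be a region without ports of $Z$. Then $X\ne V$ and
$d_{G_Z}(X)=d_G(X)\ge k$. So the component of $X$ has two attachments, which gives
(2). For an edge joining two hubs, the tree path between the images of its ends
passes through a connector. Each connector is passed by fewer than $k$ such paths,
which gives (3).
\end{proof}

\begin{lemma}\label{lem:compress}
There is a constant $c_1$ such that a switch graph with $N\ge1$ switches can be
turned in linear time into an equivalent normal switch graph with at most $c_1N$
vertices.
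\end{lemma}
\begin{proof}
Take $Z=S$, and let $Q$ be the closure of the set of images of all ports. Then
$|Q|\le 2bN$. No small cut of any $G(U)$ splits a hub, so contracting each hub
gives an equivalent switch graph. No region contains a port. By
Lemma~\ref{lem:regions}, there are at most $|Q|$ regions, each left by fewer than
$2k$ edges. Shrink all of them. By Lemma~\ref{lem:regions}.(3), only $O(N)$
vertices and edges remain. Now expand all vertices.
\end{proof}

We call this \emph{compressing} the switch graph.

\section{Settling Switches in Linear Time}\label{sec:settle}

We want to find a maximal feasible set. A switch $s$ is \emph{settled} as follows.
If $\{s\}$ is feasible, we throw $s$ and make $B_s$ fixed. Otherwise we \emph{keep}
$s$ and make $A_s$ fixed. In both cases $s$ leaves $S$. The result is again a switch
graph, and it is normal if the old one was. Supersets of infeasible sets are
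infeasible, so settling all switches, in any order, throws a maximal feasible set.

The procedure \textsc{Settle} (Algorithm~\ref{alg:settle}) settles all switches of
a normal switch graph with $n$ vertices and $N$ switches. We call $\Phi=n+N$ the
\emph{weight} of the call. The procedure uses the constants
\begin{gather*}
\theta=16kb,\qquad \beta=2k+b\theta,\qquad \beta'=(b+1)\beta,\qquad
h=2(k+1)^{2^{\beta'}},\\
R=4b\bigl((c_1+1)(\beta+h)+c(\beta')\bigr)+2 .
\end{gather*}
It is essential that none of the other constants depends on $R$.

\begin{algorithm}[t]
\caption{Settling all switches of a normal switch graph.}\label{alg:settle}
\begin{algorithmic}
\Procedure{Settle}{$\cG$}
\State If $N=0$, return. If $n>c_1N$, compress $\cG$.
\State Choose a maximal set $Z$ of switches at pairwise distance more than $2R$;
$t\gets|Z|$.
\State If $t\le\theta$, settle all switches directly and return.
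\State Compute hubs and regions for $Z$; let $W$ be the union of the regions.
\If{$|W|<Rt/2$}
\State Settle at least $t/4$ switches of $Z$. \Comment{Lemma~\ref{lem:case1}}
\Else
\State Settle all switches with a port in $W$; shrink the regions.
\Comment{Lemma~\ref{lem:case2}}
\EndIf
\State Call \textsc{Settle} on the remaining switch graph.
\EndProcedure
\end{algorithmic}
\end{algorithm}

We explain the preparatory steps first. After the first line we have $n\le c_1N$,
and the weight has not increased. From now on, $n$ and $\Phi$ refer to this stage.
The distance between two switches is the distance between their port sets in
$G=G(\emptyset)$. We choose $Z$ greedily in linear time. Each choice excludes at
most $b\Delta^{2R+1}$ switches, because degrees are bounded and port sets are
disjoint. Hence
\begin{equation}\label{eq:t}
t\ \ge\ \varepsilon\Phi,\qquad\text{where }
\varepsilon^{-1}=(c_1+1)\,b\,\Delta^{2R+1}.
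\end{equation}
If $t\le\theta$, the switch graph therefore has constant size. Assume $t>\theta$.

Compute a rooted cut tree $(T,\gamma)$ of $G_Z$. Suppose that the nodes of $T$
carry nonnegative loads with total $L$, and let $y>0$. We can mark at most $L/y$
nodes so that each component of the unmarked nodes has load at most $y$: work
upwards, and whenever the remaining subtree of a node has load more than $y$, mark
the node and cut off that subtree. We do this twice. The first time, the load of a
node is the number of ports of $Z$ mapped to it, and $y=\theta$. The second time,
it is the number of vertices mapped to it, and $y=16kn/t$. Each run marks at most
$t/(16k)$ nodes, and the first marks at least one. Let $Q$ be the closure of the
marked nodes, and let $\ell$ be the number of regions. By
Lemma~\ref{lem:regions} and~\eqref{eq:t},
\begin{equation}\label{eq:regions}
|Q|\le \frac{t}{4k},\qquad \ell\le 2bt,\qquad\text{and}\qquad
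d_G(X)\le\beta,\quad |X|=O(1)\quad\text{for each region }X.
\end{equation}
Moreover, no region equals $V$, because a region has at most $\theta<t$ ports of
$Z$.

If the regions are small in total, most switches of $Z$ are closely surrounded by
hubs. Many of them can then be settled by inspecting their surroundings.

\begin{lemma}\label{lem:case1}
If $|W|<Rt/2$, we can settle at least $t/4$ switches in time $O(n)$.
\end{lemma}
\begin{proof}
For $z\in Z$, let $C_z$ be the set of vertices reachable from $P_z\cap W$ in
$G_Z[W]$. Call $z$ \emph{shallow} if $|C_z|<R$. If $z$ is not shallow, then $W$
contains $R$ vertices at distance less than $R$ from $P_z$. These vertex sets are
disjoint for different $z$. Hence at least $t/2$ switches are shallow.

For a shallow $z$, let $D_z$ be the graph formed by $(P_z,A_z)$ and all edges of
$G_Z$ with an end in $C_z$. It is connected and lies within distance $R$ of $P_z$.
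So the graphs $D_z$ are disjoint, and $D_z$ contains no port of another switch of
$Z$. Each vertex of $D_z$ outside $C_z$ lies in a hub. We call the hubs that meet
$D_z$ the \emph{hubs of $z$}, and we view $z$ as a hyperedge on these hubs.

We select hyperedges in $k$ rounds. In each round, a graph search selects at most
$|Q|$ of the hyperedges not selected before, in such a way that they have the same
connected components as all hyperedges not selected before. Call the shallow
switches that are never selected \emph{free}. There are at least
$t/2-k|Q|\ge t/4$ of them.

We settle the free switches one at a time. Let $z$ be the next one, let $G'$ be the
current graph, which has no small cut, and let $G''$ arise from $G'$ by throwing
$z$. We claim that $G''$ has a small cut if and only if $d_{G''}(Y)<k$ for some
nonempty $Y\subseteq C_z$. This condition can be tested in constant time, so the
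claim proves the lemma. The condition is sufficient because $C_z\ne V$.

Conversely, let $\delta(Y)$ be a small cut of $G''$. It splits no hub, since $G''$
contains $G_Z$. Suppose it separates two hubs of $z$. As $z$ was available in every
round, each round selected a switch $y$ with hubs on both sides. The connected
graph $D_y$ is contained in $G''$ and has an edge in the cut. This gives $k$
distinct edges in the cut, a contradiction.

So we may assume that $Y$ avoids all hubs of $z$. Every edge of $G''$ that leaves
$C_z$ ends in one of these hubs. Hence no edge joins $Y\cap C_z$ to
$Y\setminus C_z$, and $d_{G''}(Y\setminus C_z)<k$. The set $Y\setminus C_z$
contains no port of $z$, so $d_{G'}(Y\setminus C_z)<k$ as well. Since $G'$ has no
small cut, $Y\setminus C_z$ is empty.
\end{proof}

If the regions are large in total, we settle all switches inside them. A region
may contain many more than $h$ switches, but we will see that it has to consult
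the rest of the graph at most $h$ times.

The consultations are recursive calls. To \emph{settle a subset} $S'\subseteq S$,
copy the switch graph and, in the copy, remove each switch $s\notin S'$ and make
its $A_s$ fixed. Compress the copy and call \textsc{Settle} on it. This yields a
maximal feasible subset of $S'$. In the original, throw these switches and keep the
rest of $S'$. The cost is $O(n)$ plus a call of weight at most $(c_1+1)|S'|$.

\begin{lemma}\label{lem:case2}
We can settle all switches with a port in $W$ and replace what remains by an
equivalent normal switch graph with at most $n-|W|+c(\beta')\ell$ vertices. This
takes time $O(n)$ plus recursive calls of total weight at most
$(c_1+1)(\beta+h)\ell$.
\end{lemma}
\begin{proof}
A switch $s$ \emph{straddles} a region $X$ if it has ports both in $X$ and outside
$X$. Then $A_s$ has an edge in $\delta_G(X)$, so at most $\beta$ switches straddle
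$X$. We first settle the subset of all straddling switches, which has size at most
$\beta\ell$. Afterwards, for every region $X$, the set $\delta(X)$ consists of at
most $\beta'$ fixed edges. Each remaining switch is either \emph{inside} one
region, meaning that all its ports are there, or has no port in $W$.

From here on, feasibility refers to this switch graph, and $U$ is the set of
switches thrown since this point. The set $U$ only grows and is always feasible.
For a region $X$, let $U_X$ be the part of $U$ inside $X$. The \emph{type} of a set
$I$ of switches inside $X$ is the type of $X$ in $G(I)$. It can be computed in
constant time by~\eqref{eq:regions}. Lemma~\ref{lem:type} implies:
\begin{quote}
$(*)$ Let $I$ and $I'$ be sets of switches inside $X$ of the same type, and let $O$
contain no switch inside $X$. Then $I\cup O$ is feasible if and only if $I'\cup O$
is feasible.
\end{quote}
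Each region $X$ has a table, initially empty, that labels some types \emph{good} or
\emph{bad}. We maintain the following invariant, which is not affected when $U$
grows.
\begin{compactitem}
\item If $\tau$ is good, then some $I\subseteq U_X$ has type $\tau$.
\item If $\tau$ is bad, then there are a set $I$ inside $X$ of type $\tau$ and a
set $O\subseteq U\setminus U_X$ such that $I\cup O$ is infeasible.
\end{compactitem}
Let $s$ be an unsettled switch inside $X$, and let $\tau$ be the type of
$U_X\cup\{s\}$. If $\tau$ has a label, with witness $I$, then by $(*)$ the set
$U\cup\{s\}$ is feasible if and only if $I\cup(U\setminus U_X)$ is. If $\tau$ is
good, the latter set is contained in $U$ and hence feasible. If $\tau$ is bad, it
contains $I\cup O$ and is hence infeasible. In both cases the table settles $s$.

We proceed in rounds. In each round we visit the regions one after the other. In
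each region we settle switches by the table until none is left or we meet a switch
whose type $\tau$ has no label. That switch becomes \emph{pending}. Then we settle
the subset of the at most $\ell$ pending switches. If the pending switch $s$ of $X$
is thrown, we label $\tau$ good, with witness $I=U_X$. If it is kept, we label
$\tau$ bad, with witnesses $I=U_X\cup\{s\}$ and $O=U\setminus U_X$.

In every round, each region either finishes or gains a label. So at most $h$ rounds
make a recursive call, and each round takes time $O(n)$ apart from that call. In
the end no region contains a port, and we shrink all regions.
\end{proof}

\begin{theorem}\label{thm:switch}
For fixed $k$ and $b$, a maximal feasible set of a switch graph can be found in
time $O(|V|+|F|+|S|)$.
\end{theorem}
\begin{proof}
If $S\neq\emptyset$, compress the switch graph and call \textsc{Settle}. A call of
weight $\Phi$ takes time $O(\Phi)$ apart from its recursive calls. If $|W|<Rt/2$,
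it makes one recursive call, of weight at most $\Phi-t/4$. Otherwise, by
Lemma~\ref{lem:case2}, the bound $\ell\le2bt$, and the choice of $R$, its recursive
calls have total weight at most
\[
(c_1+1)(\beta+h)\ell+\Bigl(\Phi-\frac{Rt}{2}+c(\beta')\ell\Bigr)\ \le\ \Phi-t.
\]
By~\eqref{eq:t}, the total is at most $(1-\varepsilon/4)\Phi$ in both cases. So the
weights of the recursion levels decrease geometrically, and the running time is
linear.
\end{proof}

\begin{corollary}\label{cor:minimal}
For fixed $k$, a minimal $k$-edge-connected spanning subgraph of a
$k$-edge-connected graph can be found in time $O(n+m)$.
\end{corollary}
\begin{proof}
Delete the loops. For each other edge $e$, create a switch with $A_s=\{e\}$ and
$B_s=\emptyset$.
\end{proof}

\section{Splitting a Graph into Pieces}\label{sec:pieces}

A \emph{rooted graph} $(G,\rho)$ is a minimal $k$-edge-connected graph $G$ with a
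vertex $\rho$ of degree $k$. To \emph{reduce} it is to list reductions that turn
$G$ into $K_2^k$ without removing $\rho$. The part of a graph behind a tight cut
can be reduced on its own.

\begin{lemma}\label{lem:glue}
Let $X$ be a tight set of a minimal graph $G$, and let $G_X$ arise by contracting
$V\setminus X$ to a vertex $\rho_X$. Any list that reduces $(G_X,\rho_X)$ can be
applied unchanged to $G$. The result is $G$ with $X$ contracted, up to the names of
the contracted vertex and of its $k$ half-edges.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sound}, all graphs along the list are $k$-edge-connected. The
vertex $\rho_X$ starts with $k$ half-edges and cannot gain any. So it never loses a
half-edge and never has a loop, and the list mentions only half-edges at vertices
of $X$. Whether a reduction is legal depends only on the degrees and loops of the
removed vertices and on the edges between them. It therefore makes no difference
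if the $k$ half-edges of $\rho_X$ are returned to their vertices in $G$. In the
end, a single vertex of $X$ remains, with one edge for each edge of $\delta(X)$.
\end{proof}

Let $(G,\rho)$ be a rooted graph with $n\ge3$ vertices. Let $\cL$ be a laminar
family of tight sets $X\subseteq V-\rho$ with $2\le|X|\le n-2$. Every set
$X\in\cL\cup\{V-\rho\}$ defines a \emph{piece}: contract $V\setminus X$ to the root
of the piece, and contract each maximal member of $\cL$ properly contained in $X$
to a vertex. By Lemma~\ref{lem:tight}.(3), pieces are rooted graphs. Each has at
least three vertices. A graph is \emph{prime} if it has no nontrivial tight cut.

We give a piece $H$ the weight $w(H)=2|V(H)|-5\ge1$. The $|\cL|+1$ pieces have
$n+2|\cL|$ vertices in total, so
\begin{equation}\label{eq:weight}
\sum_{H}w(H)=2n-5-|\cL|.
\end{equation}

\begin{lemma}\label{lem:pieces}
In time $O(n+m)$ we can compute a family $\cL$, together with its pieces, such that
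all pieces are prime. If $k$ is odd, every nontrivial tight cut of $G$ is
$\delta(X)$ for some $X\in\cL$.
\end{lemma}
\begin{proof}
We use the kind of auxiliary graph by which~\cite{Korhonen} turns edge cuts into
vertex separators. The simple graph $G^*$ has a clique $K_v$ of size $k+1$ for each
vertex $v$ of $G$. It also has one vertex for each edge $e=uv$ of $G$, adjacent to
all of $K_u\cup K_v$. Apply Theorem~\ref{thm:korhonen}.(2) to $G^*$. Every clique
lies in a bag, and adjacent bags share at most $k$ vertices. So $K_v$ lies in the
bag of exactly one node $\gamma(v)$. This bag contains each edge $e$ at $v$, because
$K_v\cup\{e\}$ is a clique. Consequently, an edge $uv$ lies in all bags on the path
from $\gamma(u)$ to $\gamma(v)$.

Root the tree at $\gamma(\rho)$. For a node $x$ other than the root, let $X_x$ be
the set of vertices mapped into the subtree of $x$. The set $\delta(X_x)$ lies in
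the bags of both $x$ and its parent, so $X_x$ is empty or tight. Let $\cL$ consist
of the distinct sets $X_x$ with $2\le|X_x|\le n-2$. We find it by counting vertices
in subtrees. To build the pieces, we follow each edge of $G$ through the inclusion
tree of $\cL$. This takes time $O(n+m+k|\cL|)$, because each member of $\cL$ is left
by $k$ edges.

Let $H$ be the piece of $X$, and let $x$ be the lowest node with $X_x=X$. If there
is no such node, then $X=V-\rho$, and we let $x$ be the root. Suppose that the path
from $\gamma(u)$ to $\gamma(v)$ avoids $x$ for some edge $uv$. Then $u$ and $v$ are
both outside $X$, or both in a member of $\cL$ properly contained in $X$. In either
case $uv$ is not an edge of $H$. Thus all edges of $H$ lie in the bag of $x$.

Now suppose that $H$ has a nontrivial tight cut $D$. By
Lemma~\ref{lem:tight}.(1), there are edges $f$ and $g$ of $H$ inside its two sides.
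The set $D$ is also a cut of $G$, so it separates $f$ from $g$ in $G^*$. Then $D$
meets all paths between $D\cup\{f\}$ and $D\cup\{g\}$, which are subsets of size
$k+1$ of one bag. This contradicts Theorem~\ref{thm:korhonen}.(2). So $H$ is prime.

Finally, let $k$ be odd, and let $\delta(Y)$ be a nontrivial tight cut with
$\rho\notin Y$. By Lemma~\ref{lem:tight}.(2), the family $\cL\cup\{Y\}$ is laminar.
If $Y\notin\cL$, consider the smallest member of $\cL\cup\{V-\rho\}$ that contains
$Y$. Its piece has $\delta(Y)$ as a nontrivial tight cut, which is impossible.
\end{proof}

\section{Many Reductions at Once}\label{sec:batch}

Let $(H,\rho)$ be a prime rooted graph with $n\ge3$ vertices. Every edge lies in a
tight cut, and that cut is trivial. So every edge has an end of degree $k$, and $H$
has at most $kn$ edges.

Each edge $e$ of $H-\rho$ defines a \emph{site} $(e,C)$ with \emph{core} $C$. For
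odd $k$, the core consists of all ends of $e$ that have degree $k$. For even $k$, it
consists of one such end. A \emph{move} at the site is a reduction (R2) or (R3) that
removes exactly the vertices of $C$ and, if $k$ is odd, begins by deleting $e$. A
site has at most $(k!)^2$ moves.

\begin{lemma}\label{lem:sites}
In time $O(n)$ we can choose $p\ge(n-2)/(2k^2)$ sites whose cores are pairwise
disjoint and nonadjacent. At least two vertices lie in none of these cores.
\end{lemma}
\begin{proof}
The graph $H-\rho$ is connected by Lemma~\ref{lem:tight}.(1), so there are at least
$n-2$ sites. Choose sites greedily. Let $N[C]$ consist of $C$ and its neighbors; it
has at most $2k$ vertices. Choosing $(e,C)$ excludes the sites whose core meets
$N[C]$. The edge of such a site is incident with a vertex of degree $k$ in $N[C]$,
so at most $2k^2$ sites are excluded, counting $(e,C)$ itself.

Suppose that $\rho$ is the only vertex outside the chosen cores. Since $H-\rho$ is
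connected and $n\ge3$, it is then a single core $C$ with two vertices, and $k$ is
odd. But $d(C)$ is even, whereas $d(C)=d(\rho)=k$.
\end{proof}

From now on we consider only the chosen sites. A move at one site does not touch
the edges at another core. Hence moves at different sites commute, and they remain
legal reductions when other moves are made. A move is \emph{safe} if its result is
$k$-edge-connected.

\begin{lemma}\label{lem:maxmoves}
In time $O(n)$ we can make moves at some of the sites so that the resulting graph
$H'$ is $k$-edge-connected and no unused site has a safe move in $H'$.
\end{lemma}
\begin{proof}
Number the moves of each site. In round $j=1,\dots,(k!)^2$, we create one switch
$s$ for each unused site $(e,C)$ that has a $j$-th move. Its ports are $N[C]$, and
$A_s$ is the set of edges incident with $C$. The set $B_s$ contains the edges that
replace $A_s$ when the move is made. It also contains, for each vertex of $C$, $k$
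parallel edges to a vertex of $N[C]\setminus C$. All other edges of the current
graph are fixed. We can take $b=3k$.

Throwing a set of switches makes the corresponding moves, except that each removed
vertex stays attached by $k$ parallel edges to a vertex outside all cores. Such
vertices do not affect the existence of a small cut. So a set is feasible if and
only if its moves together give a $k$-edge-connected graph. Undoing a move is a
Mader operation, so subsets of feasible sets are feasible by
Lemma~\ref{lem:sound}. We make the moves of a maximal feasible set, found by
Theorem~\ref{thm:switch}.

Suppose that the $j$-th move of an unused site is safe in $H'$. Make it, and undo
all moves made after round $j$. By Lemma~\ref{lem:sound}, the result is
$k$-edge-connected. This contradicts maximality in round $j$.
\end{proof}

The splitting-off theorem tells us why a site can remain unused.

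\begin{lemma}\label{lem:blocked}
If $k$ is even, all sites are used. If $k$ is odd and $(e,C)$ is unused, then $e$
lies in a tight cut of $H'$ that separates two vertices outside $C$.
\end{lemma}
\begin{proof}
The core of an unused site still consists of loopless vertices of degree $k$ in
$H'$. For even $k$, Theorem~\ref{thm:split} gives a safe move at once.

Let $k$ be odd and suppose that there is no such cut. Then $H'-e$ is
$(k-1)$-edge-connected, where $k-1\ge2$, and $\lambda(u,v)\ge k$ holds in $H'-e$ for
all $u,v\notin C$. If $C=\{z\}$, we split off $z$ by Theorem~\ref{thm:split} and
obtain a safe move.

Let $C=\{z,z'\}$. Since $d(C)\ge k$, at most $r$ edges of $H'$ join $z$ and $z'$.
Split off $z'$ in $H'-e$ by Theorem~\ref{thm:split}. The result is still
$(k-1)$-edge-connected. As $z$ has only $k-1$ half-edges, it has no loop. So we can
split off $z$ in the same way. This is a safe move of the form (R3). In every case
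we contradict Lemma~\ref{lem:maxmoves}.
\end{proof}

Let $H''$ be a minimal $k$-edge-connected spanning subgraph of $H'$. The vertex
$\rho$ still has its $k$ half-edges, so $(H'',\rho)$ is a rooted graph.

\begin{lemma}\label{lem:progress}
Either $H''=K_2^k$, or the pieces of $(H'',\rho)$ given by Lemma~\ref{lem:pieces}
have total weight at most $\bigl(1-\frac1{8k^4}\bigr)w(H)$.
\end{lemma}
\begin{proof}
Assume that $H''$ has at least three vertices. Let $q$ be the number of used sites,
and let $\cL$ be the family computed for $H''$. Each move removes a vertex, so
by~\eqref{eq:weight} the total weight is at most $w(H)-2q-|\cL|$. We claim that
\[
p\le q+2k^2q+k|\cL|.
\]
For even $k$ we have $p=q$. For odd $k$, consider an unused site $(e,C)$ and its
cut from Lemma~\ref{lem:blocked}.

If the cut is trivial, it is $\delta(u)$ for an end $u\notin C$ of $e$. Then $u$ has
degree $k$ in $H'$, but by the definition of the core it had larger degree in $H$.
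So $u$ is a neighbor of a removed core. There are at most $2kq$ such vertices $u$,
and each accounts for at most $k$ sites.

If the cut is nontrivial, it is also a nontrivial tight cut of $H''$, because none
of its edges can be deleted. By Lemma~\ref{lem:pieces}, it belongs to a member of
$\cL$. Each member accounts for at most $k$ sites. This proves the claim.

It follows that $2q+|\cL|\ge p/(2k^2)\ge (n-2)/(4k^4)\ge w(H)/(8k^4)$.
\end{proof}

\section{A Linear Time Algorithm}\label{sec:linear}

Algorithm~\ref{alg:reduce} reduces a rooted graph. It treats the pieces from the
inside out. Each piece is simplified as in Section~\ref{sec:batch} and is then
handled recursively.

\begin{algorithm}[t]
\caption{Reducing a rooted graph to $K_2^k$.}\label{alg:reduce}
\begin{algorithmic}
\Procedure{Reduce}{$G,\rho$}
\State If $G$ has two vertices, return.
\State Compute $\cL$ and its prime pieces. \Comment{Lemma~\ref{lem:pieces}}
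\For{$X\in\cL\cup\{V-\rho\}$, each set after its subsets}
\State Let $(H,\rho_X)$ be the piece of $X$, with its contracted vertices renamed.
\State Compute $H'$ and output the moves made.
\Comment{Lemmas~\ref{lem:sites} and~\ref{lem:maxmoves}}
\State Compute $H''$ and output the edge deletions.
\Comment{Corollary~\ref{cor:minimal}}
\State \Call{Reduce}{$H'',\rho_X$}
\EndFor
\EndProcedure
\end{algorithmic}
\end{algorithm}

The renaming works as follows. When the piece of a set $Y\in\cL$ has been reduced,
one vertex other than its root survives. The mates of the root's half-edges tell us
which half-edge of this vertex represents which edge of $\delta(Y)$. In the
enclosing piece, we give these names to the contracted vertex $Y$ and its $k$
half-edges. This takes constant time. As a result, the output refers only to
half-edges of the input graph.

\begin{lemma}\label{lem:reduce}
\textsc{Reduce} reduces a rooted graph in time $O(n+m)$.
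\end{lemma}
\begin{proof}
Every piece has a site, so the total weight of the pieces of $H''$ is less than
$w(H)$ by Lemma~\ref{lem:progress}, and the recursion terminates. For correctness
we use induction on the depth of the recursion. The iteration for $X$ outputs a
list that reduces $(H,\rho_X)$. By Lemma~\ref{lem:glue}, the earlier iterations
have contracted each maximal member of $\cL$ inside $X$. So $H$ is the current
graph with everything outside $X$ contracted, and by the same lemma the iteration
contracts $X$. The last iteration contracts $V-\rho$ and leaves $K_2^k$.

To each piece $H$ we charge the computation of $H'$, of $H''$, and of the pieces of
$H''$. Since $H$ has at most $k|V(H)|$ edges, the charge is $O(w(H))$. The pieces on
the top level have total weight less than $2n$ by~\eqref{eq:weight}. By
Lemma~\ref{lem:progress}, the total weight decreases by a factor of $1-1/(8k^4)$
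from each level to the next. So the charges sum to $O(n)$.
\end{proof}

We can now state our main result.

\begin{theorem}\label{thm:main}
There are a computable function $f$ and a deterministic algorithm with the following
property. Given $k\ge2$ and a graph $G$ with $n\ge2$ vertices and $m$ edges, the
algorithm returns a cut of $G$ with fewer than $k$ edges or a Mader sequence for
$G$. Its running time is $f(k)\,n+O(m)$, where the constant in $O(m)$ is absolute.
\end{theorem}
\begin{proof}
The algorithm of Nagamochi and Ibaraki~\cite{NI} finds, in time $O(n+m)$
independently of $k$, a spanning subgraph with at most $k(n-1)$ edges in which
$\min\{k,d(X)\}$ is unchanged for every $X$. Compute a cut tree of this subgraph.
If two vertices have different images, a tree edge between the images gives a set
$X$ with $d_G(X)<k$, and we return its cut.

Otherwise the subgraph is $k$-edge-connected. Make it minimal by
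Corollary~\ref{cor:minimal}, and output a reduction (R1) for every edge of $G$
deleted so far. By Lemma~\ref{lem:tight}.(3), there is a vertex $\rho$ of degree
$k$. Call \textsc{Reduce} with this root. The complete output, read backwards, is a
Mader sequence.
\end{proof}

We have not tried to optimize $f$. With $b=3k$ we have $\beta'=O(k^4)$, the radius
$R$ is doubly exponential in $\beta'$, and $\varepsilon^{-1}$ is exponential in
$R\log k$. Thus $f(k)$ is at most triply exponential in $O(k^4)$.

\section{Verifying the Mader Sequence}\label{sec:verify}

A cut is checked by counting the edges that leave the given vertex set. To check a
list of reductions, we store the mate of every half-edge and the number of
half-edges at every vertex. We then execute the list and test the following.
\begin{compactitem}
\item Every half-edge named in a record is still present.
\item For (R2) and (R3), each removed vertex has exactly $k$ half-edges and no
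loop, and the record uses each of its half-edges exactly once.
\item For (R3), $k$ is odd, the deleted edge joins $z$ and $z'$, at most $r$ edges
join these vertices, and splitting off $z'$ creates no loop at $z$.
\item The final graph is $K_2^k$.
\end{compactitem}
A record is checked and executed in time proportional to the number of half-edges
it removes. The total time is therefore $O(n+m)$, with a constant independent of
$k$. If all tests succeed, the graph is $k$-edge-connected by
Lemma~\ref{lem:sound}. Nothing else in this paper is needed to trust the checker.

\section{Orientations and Spanning Trees}\label{sec:orient}

Nash-Williams~\cite{NW} showed that every $2r$-edge-connected graph has an
$r$-arc-connected orientation. It is well known that such an orientation, and
arc-disjoint arborescences in it, can be obtained by undoing splitting-off
operations~\cite{Lovasz,BHKP}. With Theorem~\ref{thm:main}, this takes linear time.

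\begin{corollary}
Fix $r\ge1$. Given a $2r$-edge-connected graph, we can find in time $O(n+m)$ an
$r$-arc-connected orientation and $r$ arc-disjoint spanning arborescences of it
with a common root. In particular, we obtain $r$ edge-disjoint spanning trees.
\end{corollary}
\begin{proof}
Follow a Mader sequence for $k=2r$. Orient $r$ edges of $K_2^{2r}$ in each
direction, and orient added edges arbitrarily. When an arc $uv$ is pinched with
$z$, replace it by the arcs $uz$ and $zv$. Directed paths between old vertices
survive, and $z$ has $r$ entering and $r$ leaving arcs. So the orientation stays
$r$-arc-connected.

Initially, each arborescence is one arc leaving the root. For each arborescence we
keep a linear order of the vertices in which parents precede their children. The
structure of~\cite{DietzSleator} supports insertions and comparisons in constant
time.

Consider a pinching with new vertex $z$. If an arborescence contains pinched arcs,
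let $uv$ be the one whose head comes first in its order. The arborescence receives
the arc $uz$, and the arc $zv'$ for each of its pinched arcs $u'v'$. We insert $z$
immediately before $v$. Every other arborescence receives an unused arc entering
$z$ and puts $z$ last. Such arcs are available, because $r$ arcs enter $z$ and each
arborescence takes only one. In each arborescence, every vertex except the root
again has exactly one parent, and the parent precedes it. Each operation takes
constant time.
\end{proof}

\section{Conclusion}

For every fixed $k$, edge-connectivity can be certified in linear time by a Mader
sequence. The algorithm rests on a procedure that performs a maximal set of local
modifications without creating a small cut. The same procedure yields minimal
$k$-edge-connected spanning subgraphs.

The dependence on $k$ makes the algorithm impractical, and for $k=3$ the algorithms
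of~\cite{MNS,Tsin} are far simpler. It would be interesting to make $f$ polynomial,
or to find a practical linear time algorithm for $k=4$. We also leave open whether
the $k$-edge-connected components of an arbitrary graph can be certified in linear
time for $k\ge4$, as they can for $k=3$~\cite{MNS}. A version of
Theorem~\ref{thm:switch} that protects only a given set of terminals would be a
natural first step.

\end{document}
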